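\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Property A is hereditary coarse embeddability}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a bounded geometry metric space has Yu's property A if and only if every space that maps regularly into it embeds coarsely into Hilbert space. For a graph of bounded degree, property A is equivalent to uniform coarse embeddability of the connected subgraphs, each taken with its own path metric. Hilbert space may be replaced here by $L^p$ for any finite $p$. This gives a description by embeddings of the spaces on which limit operators detect Fredholmness. It also shows that coarse embeddability does not pass to subgraphs, and that the infinite percolation clusters of a non-exact group almost surely embed coarsely into no $L^p$.
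\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected graph of bounded degree, and let $Y$ be a connected subgraph with its own path metric. Points that are close in $X$ may be very far apart in $Y$, so the geometry of $Y$ need not resemble that of any subspace of $X$. Nonetheless, a band operator on $\ell^2(Y)$, meaning a bounded matrix supported within bounded distance of the diagonal, is also a band operator on $\ell^2(X)$. A theorem about all band-dominated operators on $X$ is therefore a theorem about all of these subgraphs at once. The basic example is the following result of \v{S}pakula and Willett, the `only if' part of which rests on \cite{RW}.

\begin{theorem}\cite[Theorem 5.1 and Corollary 8.3]{SW}\label{thm:SW}
Let $X$ be a strongly discrete metric space of bounded geometry. Then invertibility of all limit operators characterises the Fredholm band-dominated operators on $\ell^2(X)$ if and only if $X$ has property A. \qed
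\end{theorem}

Property A was introduced by Yu \cite{Yu} as a sufficient condition for coarse embeddability into Hilbert space, which in turn implies the coarse Baum--Connes conjecture. For a finitely generated group it is the same as exactness \cite{GK,Ozawa}. Whether Yu's two conditions are equivalent was an open problem for a decade. Nowak \cite{Nowak} separated them among locally finite spaces, Arzhantseva, Guentner and \v{S}pakula \cite{AGS} among spaces of bounded geometry, and Osajda \cite{Osajda} among groups.

Property A passes from a graph to its subgraphs, as Theorem \ref{thm:SW} would lead one to expect. The purpose of this paper is to show that this is the \emph{only} difference between the two conditions.

\begin{theorem}\label{thm:intro}
Let $X$ be a connected graph of bounded degree, and let $p\in[1,\infty)$. Then $X$ has property A if and only if its finite connected induced subgraphs, with their own path metrics, embed uniformly coarsely into $L^p$.
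\end{theorem}

\noindent For general metric spaces the role of subgraphs is played by regular maps: see Theorem \ref{main}. Thus the spaces with property A form the largest class of coarsely embeddable spaces that is closed under pulling back along regular maps.

Some consequences are as follows. There is a coarsely embeddable graph of bounded degree with an induced subgraph that embeds coarsely into no $L^p$; in particular, a bounded degree graph can have a Lipschitz map to Hilbert space with uniformly finite preimages of balls, and yet no coarse embedding. The infinite clusters of Bernoulli percolation on a Cayley graph are almost surely coarsely embeddable if the group is exact, and almost surely not otherwise. Finally, the proof is quantitative, and shows that a finite graph of girth $g$ with degrees between $3$ and $\Delta$ has an induced subgraph whose $L^p$-distortion is at least a constant multiple of $g$.\\

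Here is an outline of the argument. The usual obstruction to coarse embeddability is a weakly embedded expander, and this is not available: if $X$ is coarsely embeddable, then no subgraph of $X$ weakly contains an expander. The relative expanders of Arzhantseva and Tessera \cite{AT} avoid weakly embedded expanders, but they are built from particular groups with relative property (T), whereas we have to work inside an arbitrary space. We use counting instead.

If $X$ does not have property A, we find in it finite families of walks of one fixed length, whose pattern of contacts is a graph of large degree and arbitrarily large girth. Most of the walks can be regarded as switches. Keeping such a walk leaves two marked points close together, and discarding it puts them far apart, whatever is done with the other switches. Hence $m$ switches give $2^m$ patterns of near and far pairs, and we show that maps to $L^p$ cannot produce all of them.

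For $p\leq 2$ this last step is short, as $L^1$-distances are mixtures of cuts and there are few cuts. For $p>2$ there is no such reduction, since $L^p$ does not even embed coarsely into Hilbert space \cite{JR}. Here we first arrange that balls grow faster than any polynomial. We then show that a Lipschitz map to $L^p$ has an approximate description that uses only polynomially many bits in $R$ at each point of an $R$-net, for $R$ running through the large powers of two. The total length of the description is a small fraction of $m$, independently of the dimension of the target.\\

Several ingredients have antecedents. That failure of property A is witnessed by finite subgraphs which expand on small sets is a theorem of Elek \cite{Elek}, answering a question from \cite{BNSWW}. Graphs of large girth do not have property A \cite{Willett}. In the other direction, Kun \cite{Kun} extracted graphs of large girth from local expansion, as a finite analogue of the theorem of Gaboriau and Lyons \cite{GL}, and Fu, Li and Zhang \cite[Section 5]{FLZ} found such graphs, with edges of bounded length, in every space without property A. Our Proposition \ref{prop:walks} is a variant of these results, designed to produce induced subgraphs of $X$ itself.

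Counting the subgraphs of a graph of large girth goes back to Matou\v{s}ek \cite{Mat}, for targets of bounded dimension; Esperet, Harms and Kupavskii \cite{EHK} use counting of subgraphs to rule out short distance sketches in monotone classes of graphs. Lemma \ref{lem:thin} comes from work of Oveis Gharan and Sahami \cite{OS}, and Lemma \ref{lem:growth} adapts the sublinear expanders of Koml\'{o}s and Szemer\'{e}di \cite{KS}. In Proposition \ref{prop:coding}, the random rescaling of coordinates is the precision sampling of Andoni, Krauthgamer and Onak \cite{AKO}, and recording rounded displacements along a hierarchy is familiar from metric compression \cite{IW}.

\subsection*{Outline of the paper}

Section \ref{sec:prelim} fixes terminology. In Section \ref{sec:main} we state the main result, Theorem \ref{main}, and prove its easy direction. Section \ref{sec:walks} constructs the families of walks, and Section \ref{sec:coding} contains the counting argument in $L^p$; these two sections are independent of each other. They are combined in Section \ref{sec:necessity} to finish the proof. The consequences are derived in Section \ref{sec:consequences}. Appendix \ref{app} proves Elek's theorem in the form that we use.

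\section{Preliminaries}\label{sec:prelim}

Following \cite{SW}, a \emph{space} is a metric space whose distances form a discrete subset of $\R$, and in which the closed balls $B(x;r)$ of any given radius have uniformly bounded cardinality. We write $L^p$ for the real Banach space $L^p[0,1]$.

Graphs have no loops or multiple edges, and a connected graph always carries its own path metric. If $U$ is a set of vertices of a graph, then $e(U)$ is the number of edges with both ends in $U$, and $\partial U$ is the set of edges with exactly one end in $U$. For a space $X$ and $r\in\N$, we let $X_r$ be the graph on $X$ in which distinct points are adjacent if their distance is at most $r$. It has bounded degree.

\begin{definition}\label{def:ce}
A family of metric spaces $(Y_k)$ \emph{embeds uniformly coarsely} into a Banach space $E$ if there are maps $F_k:Y_k\to E$ and non-decreasing functions $\rho_\pm:[0,\infty)\to[0,\infty)$ tending to infinity such that
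$$
\rho_-(d(x,y))\leq\|F_k(x)-F_k(y)\|\leq\rho_+(d(x,y))
$$
for all $k$ and all $x,y\in Y_k$. If the family has one member, we say that it \emph{embeds coarsely}.
\end{definition}

\begin{definition}\label{def:regular}
A map $f:Y\to X$ between spaces is \emph{regular} if $\sup_{x\in X}|f^{-1}(x)|$ is finite, and for each $r$ there is $s$ such that $d(y,y')\leq r$ implies $d(f(y),f(y'))\leq s$.
\end{definition}

For graphs this is the notion used in \cite{BST}. Examples are coarse embeddings between spaces, and inclusions of connected subgraphs.

\begin{definition}\label{def:A}
A \emph{metric $2$-partition of unity} on a space $X$ is a family of functions $\phi_i:X\to[0,1]$ with $\sum_i\phi_i^2=1$, whose supports have uniformly bounded diameter and bounded multiplicity. It has \emph{$(r,\epsilon)$-variation} if $\sum_i|\phi_i(x)-\phi_i(y)|^2<\epsilon^2$ whenever $d(x,y)\leq r$. We say that $X$ has \emph{property A} if such partitions exist for all $r,\epsilon>0$; see \cite[Definition 6.1]{SW}.
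\end{definition}

We will use the failure of property A only through the following finite graphs.

\begin{definition}\label{def:expander}
Let $\epsilon\in(0,1]$ and $S\in\N$. A non-empty finite graph $G$ is an \emph{$(\epsilon,S)$-expander} if $|\partial U|\geq\epsilon|U|$ for every set $U$ contained in a ball of radius $S$ in $G$.
\end{definition}

\begin{remark}\label{rem:girth}
Nothing is required of large sets, so these graphs need not be expanders in the usual sense. For example, a finite graph with all degrees at least $3$ and girth greater than $2S+1$ is a $(1,S)$-expander: each $U$ as above spans a forest, so $|\partial U|\geq 3|U|-2|U|$.
\end{remark}

The next result is essentially Elek's \cite{Elek}. A proof is in Appendix \ref{app}.

\begin{proposition}\label{prop:elek}
Let $X$ be a space without property A. Then there are $r\geq1$ and $\epsilon\in(0,1]$ such that for every $S\in\N$ and every finite $Z\subseteq X$, the graph $X_r$ has an induced subgraph that is disjoint from $Z$ and is an $(\epsilon,S)$-expander. If $X$ is a connected graph, one can take $r=1$.
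\end{proposition}

We will twice use the following case of Hoeffding's inequality: if $J$ is a finite set, then
\begin{equation}\label{eq:hoeffding}
\bigl|\{P\subseteq J\mid |P|\leq|J|/4\}\bigr|\leq 2^{|J|}e^{-|J|/8}.
\end{equation}

\section{The main theorem}\label{sec:main}

The following statement contains Theorem \ref{thm:intro}, as separable Hilbert space embeds isometrically into every $L^p$.

\begin{theorem}\label{main}
For a space $X$, the following are equivalent:
\begin{enumerate}[(1)]
\item $X$ has property A;
\item every space with a regular map to $X$ embeds coarsely into Hilbert space;
\item every space with a regular map to $X$ embeds coarsely into $L^p$ for some $p\in[1,\infty)$, which may depend on the space.
\end{enumerate}
If $X$ is a connected graph of bounded degree, they are also equivalent to:
\begin{enumerate}[(1)]
\setcounter{enumi}{3}
\item the connected subgraphs of $X$ embed uniformly coarsely into Hilbert space;
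\item for some $p\in[1,\infty)$, the finite connected induced subgraphs of $X$ embed uniformly coarsely into $L^p$.
\end{enumerate}
\end{theorem}

Clearly (2) implies (3), and (4) implies (5). The content of the theorem is that each of (3) and (5) implies (1), and this takes up the next three sections. The remaining direction is well known, and rests on Yu's construction \cite[Theorem 2.2]{Yu}. We include it to make the uniformity in (4) visible.

\begin{proof}[Proof of Theorem \ref{main}, (1) implies (2) and (4)]
Let $f:Y\to X$ be regular, and let $k\geq1$. Choose $s$ so that $d(y,y')\leq k$ implies $d(f(y),f(y'))\leq s$, and let $\{\phi_i\}$ be a metric $2$-partition of unity on $X$ with $(s,2^{-k})$-variation. The sets $U_i=f^{-1}(\supp\phi_i)$ have at most $N_k$ points, for some $N_k\geq1$. Split $U_i$ into the classes $U_{ij}$ of the equivalence relation on $U_i$ generated by $d(y,y')\leq k$. Each class has diameter at most $kN_k$. Define unit vectors
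$$
\xi^k_y=\bigl(\phi_i(f(y))1_{U_{ij}}(y)\bigr)_{i,j},\qquad y\in Y.
$$
If $d(y,y')\leq k$, then $y$ and $y'$ never lie in different classes of the same $U_i$, so $\|\xi^k_y-\xi^k_{y'}\|<2^{-k}$. If $d(y,y')>kN_k$, the two vectors are orthogonal. Fix $y_0\in Y$ and put $F(y)=\bigoplus_k(\xi^k_y-\xi^k_{y_0})$. Then
$$
2\,|\{k\mid kN_k<d(y,y')\}|\leq\|F(y)-F(y')\|^2\leq 2d(y,y')+1,
$$
which proves (2). If $f$ is the inclusion of a connected subgraph we may take $s=k$, and then $N_k$ does not depend on the subgraph. This proves (4).
\end{proof}

\section{Random walks, and constructing graphs of large girth}\label{sec:walks}

Throughout this section $G$ is an $(\epsilon,S)$-expander with $n$ vertices, all of degree at most $\Delta$. We put
\begin{equation}\label{eq:T}
\eta=\frac{\epsilon^2}{4\Delta^2},\qquad \kappa=\frac{808}{\eta^2},\qquad T=T(\Delta,\epsilon)=\Bigl\lceil\frac{640\Delta^4\kappa^3}{\eta^3}\Bigr\rceil.
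\end{equation}
What matters about $T$ is that it depends neither on $S$ nor on $n$.

\begin{definition}\label{def:walk}
A \emph{walk} is a sequence $\gamma(0),\dots,\gamma(T-1)$ of vertices of $G$ in which consecutive terms are equal or adjacent. Two walks \emph{touch} if some vertex of one is equal or adjacent to some vertex of the other. The \emph{contact graph} of a family of walks $(\gamma_v)$ has the indices $v$ as vertices, two distinct indices being adjacent if their walks touch.
\end{definition}

\begin{proposition}\label{prop:walks}
Let $g\geq4$ be an integer with $gT\leq S$. Then there is a non-empty finite family of walks in $G$ whose contact graph has all degrees at least $100$, and has no cycle of length at most $g$.
\end{proposition}

The walks will be chosen at random. Let $L$ be the Laplacian of $G$, so that $\langle Lf,f\rangle=\sum_{xy}(f(x)-f(y))^2$, the sum being over edges. As $0\leq L\leq2\Delta$, the matrix $W=1-L/(2\Delta)$ is positive semidefinite; it is also symmetric and stochastic. Let $A$ be the sum of the identity and the adjacency matrix, so $\|A\|\leq2\Delta$, and set
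$$
Q=\sum_{s,t=0}^{T-1}W^{|s-t|}.
$$

\begin{lemma}\label{lem:trace}
If $k\geq2$ and $kT\leq S$, then
$$
\tr(Q^2)\leq n(2T/\eta)^2\quad\text{and}\quad\tr\bigl((QA)^k\bigr)\leq n(4\Delta T/\eta)^k.
$$
\end{lemma}

\begin{proof}
Fix a vertex $x_0$, and let $B=B(x_0;S)$. If $f$ is a real function supported in $B$, then applying Definition \ref{def:expander} to the sets $\{f^2>t\}$ and using the Cauchy--Schwarz inequality gives
$$
\epsilon\|f\|^2\leq\sum_{xy}|f(x)^2-f(y)^2|\leq\langle Lf,f\rangle^{1/2}(2\Delta)^{1/2}\|f\|.
$$
Hence the compression of $W$ to $\ell^2(B)$ has norm at most $1-\eta$.

Both $Q^2$ and $(QA)^k$ expand into sums of products of at most $S$ factors, each equal to $W$ or $A$. As these matrices have propagation at most one, the $(x_0,x_0)$ entry of such a product is unchanged if every factor is compressed to $\ell^2(B)$. Since $\sum_{s,t}(1-\eta)^{|s-t|}\leq2T/\eta$, the $(x_0,x_0)$ entries of $Q^2$ and $(QA)^k$ are at most $(2T/\eta)^2$ and $(4\Delta T/\eta)^k$ respectively. Now sum over $x_0$.
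\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:walks}]
Let $\gamma_1,\gamma_2,\dots$ be independent random walks with transition matrix $W$ and uniformly distributed starting point. Each $\gamma_i(s)$ is uniformly distributed, and
\begin{equation}\label{eq:twopoint}
\sum_{s,t}\PP\bigl(\gamma_i(s)=x,\ \gamma_i(t)=y\bigr)=Q_{xy}/n.
\end{equation}
Let $M$ be an independent Poisson variable with mean $m=\kappa n/T^2$, and let $\Theta_0$ be the contact graph of $\gamma_1,\dots,\gamma_M$. The expected number of ordered $k$-tuples of distinct elements of $\{1,\dots,M\}$ is $m^k$.

\emph{Step 1}: There are many edges. Let $I$ be the number of pairs $(s,t)$ with $\gamma_1(s)=\gamma_2(t)$. Then $\EE I=T^2/n$, while $\EE I^2=\tr(Q^2)/n^2$ by \eqref{eq:twopoint}. By the Cauchy--Schwarz inequality and Lemma \ref{lem:trace},
$$
\PP(\gamma_1\text{ touches }\gamma_2)\geq\PP(I>0)\geq\frac{(\EE I)^2}{\EE I^2}\geq\frac{\eta^2T^2}{4n}.
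$$
The expected number of edges of $\Theta_0$ is thus at least $m^2\eta^2T^2/(8n)=101m$.

\emph{Step 2}: Few edges meet short cycles. Let $3\leq k\leq g$, and let $\mathcal{C}_k$ be the event that $\gamma_i$ touches $\gamma_{i+1}$ for $i=1,\dots,k$, with indices taken modulo $k$. By \eqref{eq:twopoint} and independence,
$$
\PP(\mathcal{C}_k)\leq\EE\prod_{i=1}^k\sum_{s,t}A_{\gamma_i(t)\gamma_{i+1}(s)}=n^{-k}\tr\bigl((QA)^k\bigr).
$$
Hence $m^k\PP(\mathcal{C}_k)\leq n\theta^k$, where $\theta=4\Delta\kappa/(\eta T)\leq1/2$.

A random walk touches a given walk with probability at most $2\Delta T^2/n=2\Delta\kappa/m$, and a vertex of a $k$-cycle has at most $k-1$ neighbours on that cycle. Let $b$ be the sum of the degrees of those vertices of $\Theta_0$ that lie on a cycle of length at most $g$. Summing the degree of the first vertex over all tuples that form such a cycle, we get
$$
\EE b\leq\sum_{k=3}^g n\theta^k(k-1+2\Delta\kappa)\leq n\theta^3(6+4\Delta\kappa)\leq10\Delta\kappa n\theta^3\leq m,
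$$
where the last inequality is the choice of $T$ in \eqref{eq:T}.

\emph{Step 3}: Pruning. By the first two steps there is an outcome in which $\Theta_0$ has more than $b+99M$ edges. Delete all vertices on cycles of length at most $g$. The remaining graph has more than $99$ times as many edges as vertices, and this stays true when a vertex of degree at most $99$ is deleted. Deleting such vertices for as long as possible leaves a non-empty induced subgraph of $\Theta_0$ with the required properties.
\end{proof}

\section{Patterns of near and far pairs in $L^p$}\label{sec:coding}

The goal of this section is the following theorem. It makes no assumption on girth or maximal degree, and its constant does not depend on the size of the graph.

\begin{theorem}\label{thm:patterns}
For every integer $p\geq1$ there is a constant $M_p$ with the following property. Let $\Lambda$ be a non-empty finite graph with at least $16$ times as many edges as vertices. Then $\Lambda$ has a connected subgraph $\Lambda'$ such that for every $q\in[1,p]$ and every $1$-Lipschitz map $F:\Lambda'\to L^q$, there are vertices $x,y$ of $\Lambda'$ that are adjacent in $\Lambda$, are not adjacent in $\Lambda'$, and satisfy $\|F(x)-F(y)\|\leq M_p$.
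\end{theorem}

\subsection{Thin sets of edges}

We start with a consequence of the counting theorem in \cite{OS}, and give the short proof.

\begin{lemma}\label{lem:thin}
Let $(V,E)$ be a finite graph with $|E|\geq8|V|>0$. Then there is $J\subseteq E$ with $|J|>|E|/4$ such that $|\partial U\cap J|\leq|\partial U\setminus J|$ for all $U\subseteq V$.
\end{lemma}

\begin{proof}
The subsets of $E$ form a group under symmetric difference, and the sets $\partial U$ form a subgroup of order at most $2^{|V|}$. This subgroup has at least $2^{|E|-|V|}>2^{|E|}e^{-|E|/8}$ cosets. By \eqref{eq:hoeffding}, some coset consists entirely of sets with more than $|E|/4$ elements. Let $J$ be a member of this coset of least cardinality. Then $|J\triangle\partial U|\geq|J|$ for all $U$, which is the assertion.
\end{proof}

\begin{remark}\label{rem:hilbert}
This already proves Theorem \ref{thm:patterns} for $p\leq2$, with $M_p=3$. Indeed, on passing to a suitable component we may assume that $\Lambda=(V,E)$ is connected, and then so is $\Lambda'=(V,E\setminus J)$. For $F:V\to L^1$, the pseudometric $\|F(x)-F(y)\|$ is a non-negative combination of the pseudometrics $|1_U(x)-1_U(y)|$, whence
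$$
\sum_{xy\in J}\|F(x)-F(y)\|\leq\sum_{xy\in E\setminus J}\|F(x)-F(y)\|.
$$
If $F$ is $1$-Lipschitz on $\Lambda'$, the right hand side is less than $3|J|$. Finally, $L^q$ embeds isometrically into $L^1$ for $q\in[1,2]$. A reader interested only in Hilbert space can now go to Section \ref{sec:necessity}.
\end{remark}

\subsection{Subgraphs of fast growth}

For an integer $r\geq1$, put
$$
v(r)=\tfrac13\,2^{((r-1)/20)^{1/3}}.
$$
We will only use that $v$ grows faster than any polynomial.

\begin{lemma}\label{lem:growth}
Let $\Lambda$ be as in Theorem \ref{thm:patterns}. Then there are a connected subgraph $\Lambda_0$, and a non-empty set $J$ of edges of $\Lambda$ that join vertices of $\Lambda_0$ but are not edges of $\Lambda_0$, with the following property. If $r\geq1$ is an integer and $N$ is a set of at least two vertices whose mutual distances in $\Lambda_0$ exceed $2r$, then
\begin{equation}\label{eq:nets}
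|N|\leq 8|J|/v(r).
\end{equation}
\end{lemma}

\begin{proof}
Logarithms in this proof are to base two. Let $w(t)=1+1/\log(t+2)$ for $t\geq0$; this is a decreasing function with values in $(1,2]$. Choose a non-empty set $V$ of vertices of $\Lambda$ that maximises $e(V)w(e(V))/|V|$, and call the maximum $\alpha$. Then $\alpha\geq16$, so $e(V)\geq8|V|$. From now on we work in the induced subgraph $(V,E)$.

Let $U\subseteq V$, and write $a=e(U)$, $b=e(V\setminus U)$ and $c=|\partial U|$. Call $U$ \emph{small} if $a\leq b$. By maximality,
\begin{align*}
aw(a)+bw(b)\leq\alpha|V|&=(a+b+c)w(a+b+c)\\
&\leq aw(a+b+c)+bw(b)+2c.
\end{align*}
If $U$ is small and $a\geq1$, it follows that
\begin{equation}\label{eq:sublinear}
|\partial U|\geq\frac a2\bigl(w(a)-w(2a)\bigr)\geq\frac{a}{10\log^2(a+2)};
\end{equation}
here we used $\log\frac{2a+2}{a+2}\geq\log\frac43>\frac25$ and $\log(2a+2)\leq2\log(a+2)$. Moreover $(V,E)$ has no isolated vertex, as removing one would increase the quantity that was maximised. Together with \eqref{eq:sublinear}, this shows that $(V,E)$ is connected.

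Let $J\subseteq E$ be given by Lemma \ref{lem:thin}, and let $\Lambda_0=(V,E\setminus J)$. This graph contains at least half of each set $\partial U$, and in particular is connected. Fix a vertex, let $B_s$ be the ball of radius $s$ about it in $\Lambda_0$, and put $a_s=e(B_s)$, where edges are still counted in $E$. Then $a_1\geq1$. Suppose that $B_r$ is small, and put $\ell=\log(a_r+2)$. For $1\leq s<r$ the ball $B_s$ is small too, and the edges of $\partial B_s\setminus J$ lie inside $B_{s+1}$. So \eqref{eq:sublinear} gives
$$
a_{s+1}\geq a_s\Bigl(1+\frac1{20\ell^2}\Bigr)\geq a_s2^{1/(20\ell^2)}.
$$
Hence $\ell\geq(r-1)/(20\ell^2)$, and therefore $a_r\geq2^\ell/3\geq v(r)$.

Finally, let $N$ be as in the statement. The balls of radius $r$ about its points are disjoint. Of two disjoint sets, the one that spans fewer edges is small, so all but at most one of these balls are small. Thus $(|N|-1)v(r)\leq|E|<4|J|$, which implies \eqref{eq:nets}.
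\end{proof}

\subsection{Encoding a Lipschitz map}

For the rest of the section we fix an integer $p\geq1$, and write
$$
R_j=2^j,\qquad\tau_j=R_j^{-2},\qquad\Omega_j=\{0,1\}^{(12p+3)j}.
$$
Choose an integer $j_0\geq7$, depending only on $p$, such that
\begin{equation}\label{eq:j0}
\sum_{j\geq j_0}\frac{8R_j^{12p+4}}{v(R_{j-1})}\leq\frac18,
\end{equation}
and set $M_p=R_{j_0}^3$. Let $\Lambda_0$ and $J$ be as in Lemma \ref{lem:growth}, and let $V$ be the vertex set of $\Lambda_0$.

\begin{definition}\label{def:realisable}
A subset $P$ of $J$ is \emph{realisable} if there are $q\in[1,p]$ and $F:V\to L^q$ such that $\|F(x)-F(y)\|\leq1$ whenever $xy$ is an edge of $\Lambda_0$ or belongs to $J\setminus P$, and $\|F(x)-F(y)\|>M_p$ whenever $xy\in P$.
\end{definition}

\begin{proposition}\label{prop:coding}
Some subset of $J$ is not realisable.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:patterns}]
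Take $P\subseteq J$ that is not realisable, and let $\Lambda'$ be $\Lambda_0$ with the edges of $J\setminus P$ added. If $q\in[1,p]$ and $F:\Lambda'\to L^q$ is $1$-Lipschitz, then $\|F(x)-F(y)\|\leq M_p$ for some $xy\in P$, as otherwise $F$ would realise $P$.
\end{proof}

To prove the proposition, we define a small set of codes and a rule that decodes each of them to a subset of $J$. Neither will refer to a map $F$.

For $j\geq j_0$, fix a maximal set $N_j\subseteq V$ whose mutual distances in $\Lambda_0$ exceed $R_j$, and a map $\pi_j:V\to N_j$ that moves points by at most $R_j$. Let $j_1\geq j_0$ be the first index with $|N_{j_1}|=1$. For $x\in V$, put $x_{j_0}=\pi_{j_0}(x)$ and $x_{j+1}=\pi_{j+1}(x_j)$. Then $x_j\in N_j$ and $d(x,x_j)\leq2R_j$.

A \emph{code} $C$ consists of a function
$$
C_j(z):\Omega_j\to\tau_j\Z\cap[-R_j^2,R_j^2]
$$
for each $j_0\leq j<j_1$ and each $z\in N_j$. We have $|\Omega_j|=R_j^{12p+3}$, and the number of possible values is $2R_j^4+1\leq2^{R_j}$. By \eqref{eq:nets} and \eqref{eq:j0},
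\begin{equation}\label{eq:codes}
\text{there are at most }2^{|J|/8}\text{ codes.}
\end{equation}

For a real function $u$ on any set, let $\sigma_j(u)$ be the function obtained by replacing every value of modulus at most $6\tau_j$ by zero. Let $\Phi_j:\R^{\Omega_{j+1}}\to\R^{\Omega_j}$ be the linear map that sums over the words with a given prefix. Fix an orientation of each edge in $J$. Given a code $C$ and an edge $xy\in J$, define $E_j\in\R^{\Omega_j}$ by $E_{j_1}=0$ and
\begin{equation}\label{eq:decoder}
E_j=\sigma_j\bigl(\Phi_jE_{j+1}+C_j(x_j)-C_j(y_j)\bigr),\qquad j_0\leq j<j_1.
\end{equation}
Let $P(C)$ be the set of edges $xy\in J$ such that $\|E_j\|_\infty>R_j^2$ for some $j$.

\begin{claim}\label{claim}
If $P$ is realisable, then $|P\triangle P(C)|\leq|J|/4$ for some code $C$.
\end{claim}

\begin{proof}[Proof of Proposition \ref{prop:coding}]
By Claim \ref{claim} and lines \eqref{eq:codes} and \eqref{eq:hoeffding}, the number of realisable sets is at most $2^{|J|/8}\cdot2^{|J|}e^{-|J|/8}$, which is less than $2^{|J|}$.
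\end{proof}

\begin{proof}[Proof of Claim \ref{claim}]
Let $F:V\to L^q$ realise $P$. As $V$ is finite and the inequalities on $P$ are strict, we may approximate by simple functions and rescale slightly, and so assume that $F$ takes values in $\ell^q(I)$ for a finite set $I$. We construct a random code that decodes each given edge wrongly with probability at most $1/4$. The claim then follows on taking expectations.

\emph{Step 1}: The random code. Let $(U_i)_{i\in I}$ be independent and uniformly distributed in $(0,1)$. For $u\in\R^I$ define $\widehat u\in\R^I$ by $\widehat u(i)=U_i^{-1/q}u(i)$; this is linear in $u$. For $t>0$ we have $\PP(|\widehat u(i)|\geq t)=\min\{1,|u(i)|^q/t^q\}$, whence
\begin{equation}\label{eq:scaling}
\EE\bigl|\{i\mid|\widehat u(i)|\geq t\}\bigr|\leq(\|u\|_q/t)^q,\qquad
\PP(\|\widehat u\|_\infty<t)\leq\exp\bigl(-(\|u\|_q/t)^q\bigr).
\end{equation}

Independently of the $U_i$, give each $i\in I$ an infinite word of independent fair bits. Its prefix in $\Omega_j$ is called the \emph{$j$-th name} of $i$. Let $H_j:\R^I\to\R^{\Omega_j}$ sum over the coordinates with a given $j$-th name, so that $\Phi_jH_{j+1}=H_j$.

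For $j_0\leq j<j_1$ and $z\in N_j$, put $u_{j,z}=F(z)-F(\pi_{j+1}(z))$. Then $\|u_{j,z}\|_q\leq2R_j$. Write $[\,\cdot\,]_j$ for coordinatewise rounding towards zero to a multiple of $\tau_j$. We set
$$
C_j(z)=H_j[\widehat u_{j,z}]_j
$$
if this function is bounded in modulus by $R_j^2$, and $C_j(z)=0$ otherwise.

\emph{Step 2}: The scales relevant to an edge. Fix $xy\in J$, and put $\lambda=\|F(x)-F(y)\|_q$ and $D_j=F(x_j)-F(y_j)$. Then
\begin{equation}\label{eq:D}
D_{j_1}=0,\qquad D_j=D_{j+1}+u_{j,x_j}-u_{j,y_j},\qquad\bigl|\|D_j\|_q-\lambda\bigr|\leq4R_j.
\end{equation}
If $xy\notin P$, then $\lambda\leq1$, and we put $j_*=j_0$. If $xy\in P$, then $R_{j_0}^3<\lambda\leq4R_{j_1}\leq R_{j_1}^3$, and we let $j_*$ be the index with $R_{j_*}^3<\lambda\leq R_{j_*+1}^3$; thus $j_0\leq j_*<j_1$. In both cases, $\|D_{j+1}\|_q\leq9R_j^3$ for $j_*\leq j<j_1$.

For such $j$, let $\Sigma_j$ be the set of $i\in I$ that satisfy at least one of
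$$
|\widehat D_{j+1}(i)|\geq\tau_{j+1},\qquad|\widehat u_{j,x_j}(i)|\geq\tau_j,\qquad|\widehat u_{j,y_j}(i)|\geq\tau_j.
$$
By \eqref{eq:scaling},
$$
\EE|\Sigma_j|\leq(36R_j^5)^q+2(2R_j^3)^q\leq(40R_j^5)^q\leq R_j^{6p}.
$$
Note that this bound involves neither $|I|$ nor $|V|$.

\emph{Step 3}: The bad events. For $j_*\leq j<j_1$, consider the following.
\begin{enumerate}[(a)]
\item Two elements of $\Sigma_j$ have the same $j$-th name. By Markov's inequality, $|\Sigma_j|>R_j^{6p+1}$ has probability at most $1/R_j$. As the names are independent of $\Sigma_j$, the event has probability at most $1/R_j+R_j^{12p+2}/|\Omega_j|=2/R_j$.
\item One of $\|\widehat u_{j,x_j}\|_\infty$ and $\|\widehat u_{j,y_j}\|_\infty$ is at least $R_j^2$. By \eqref{eq:scaling}, this has probability at most $2(2/R_j)^q\leq4/R_j$.
\item The edge $xy$ is not in $P$, and $\|\widehat D_j\|_\infty\geq R_j^2/2$. Here $\|D_j\|_q\leq5R_j$, so the probability is at most $(10/R_j)^q\leq10/R_j$.
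\item The edge $xy$ is in $P$, $j=j_*$, and $\|\widehat D_j\|_\infty<2R_j^2$. Here $\|D_j\|_q\geq R_j^3/2$, so the probability is at most $\exp(-(R_j/4)^q)\leq4/R_j$.
\end{enumerate}
Only one of (c) and (d) applies to our edge. Hence the probability that any of these events occurs is at most $\sum_{j\geq j_0}16/R_j\leq1/4$. Assume from now on that none occurs.

\emph{Step 4}: Decoding with the true coordinates. We first run the recursion \eqref{eq:decoder} in $\R^I$. Put $e_{j_1}=0$ and, for $j_*\leq j<j_1$,
$$
w_j=e_{j+1}+[\widehat u_{j,x_j}]_j-[\widehat u_{j,y_j}]_j,\qquad e_j=\sigma_j(w_j).
$$
We show by downward induction that
\begin{equation}\label{eq:induction}
\|e_j-\widehat D_j\|_\infty\leq12\tau_j\quad\text{and}\quad\supp(e_j)\subseteq\{i\mid|\widehat D_j(i)|\geq\tau_j\}.
\end{equation}
This is trivial for $j=j_1$. If it holds for $j+1$, then \eqref{eq:D} gives
$$
\|w_j-\widehat D_j\|_\infty\leq12\tau_{j+1}+2\tau_j=5\tau_j.
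$$
At a coordinate where $|w_j|>6\tau_j$, we thus have $|\widehat D_j|>\tau_j$ and $|e_j-\widehat D_j|\leq5\tau_j$. At any other coordinate, $e_j=0$ and $|\widehat D_j|\leq11\tau_j$. This proves \eqref{eq:induction}.

\emph{Step 5}: Decoding with the names. By \eqref{eq:induction}, and because rounding is towards zero, all three summands of $w_j$ are supported in $\Sigma_j$. As (a) does not occur, $H_j$ preserves the supremum norm of functions supported in $\Sigma_j$, and commutes with $\sigma_j$ on such functions. As (b) does not occur either, $C_j(z)=H_j[\widehat u_{j,z}]_j$ for $z=x_j$ and $z=y_j$. So if $E_{j+1}=H_{j+1}e_{j+1}$, then
$$
E_j=\sigma_j(H_jw_j)=H_je_j.
$$
By induction this holds for all $j_*\leq j<j_1$. For these $j$, the number $\|E_j\|_\infty=\|e_j\|_\infty$ differs from $\|\widehat D_j\|_\infty$ by at most $12\tau_j\leq1$.

If $xy\notin P$, then $j_*=j_0$, and as (c) does not occur we get $\|E_j\|_\infty\leq R_j^2$ for every $j$. So $xy\notin P(C)$. If $xy\in P$, then as (d) does not occur we get $\|E_{j_*}\|_\infty\geq2R_{j_*}^2-1>R_{j_*}^2$. So $xy\in P(C)$. In either case the edge is decoded correctly.
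\end{proof}

\section{Necessity of property A}\label{sec:necessity}

We now combine the last two sections. The first result is a finite version of the main theorem; the constants $T$ and $M_p$ are those of line \eqref{eq:T} and Theorem \ref{thm:patterns}.

\begin{theorem}\label{thm:finite}
Let $p\geq1$ be an integer, and let $G$ be an $(\epsilon,S)$-expander with degrees at most $\Delta$. Put $T=T(\Delta,\epsilon)$, and assume that $S\geq4T$. Then $G$ has a connected induced subgraph $Y$ with the following property. For every $q\in[1,p]$ and every $1$-Lipschitz map $F:Y\to L^q$, there are $x,y\in Y$ such that
$$
d_Y(x,y)\geq S/T-2\quad\text{and}\quad\|F(x)-F(y)\|\leq3TM_p.
$$
\end{theorem}

\begin{proof}
Let $g=\lfloor S/T\rfloor$. Let $(\gamma_v)$ be the family of walks from Proposition \ref{prop:walks}, and let $\Theta$ be its contact graph.

Declare each vertex of $\Theta$ to be a \emph{hub}, independently with probability $1/20$. Call a vertex a \emph{switch} if it is not a hub and is adjacent to at least two hubs. As all degrees are at least $100$, a given vertex is a switch with probability at least
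$$
0.95\,(1-0.95^{100}-5\cdot0.95^{99})>0.9>16/20.
$$
So we may fix a choice of hubs for which there are more than $16$ times as many switches as hubs. For each switch $v$, choose two distinct hubs $a_v,b_v$ adjacent to it. Different switches give different pairs, since $\Theta$ has no $4$-cycle. Let $\Lambda$ be the graph whose vertices are the hubs and whose edges are the pairs $a_vb_v$, and let $\Lambda'$ be the subgraph given by Theorem \ref{thm:patterns}.

We \emph{keep} the hubs that are vertices of $\Lambda'$, and the switches that correspond to edges of $\Lambda'$. Let $Y$ be the subgraph of $G$ induced on the union of the kept walks. For a kept hub $a$, write $x_a=\gamma_a(0)$. If $v$ is a kept switch, then $\gamma_v$ touches both $\gamma_{a_v}$ and $\gamma_{b_v}$, so $d_Y(x_{a_v},x_{b_v})\leq3T$. As $\Lambda'$ is connected, so is $Y$.

Now let $F:Y\to L^q$ be $1$-Lipschitz. Then $a\mapsto F(x_a)/(3T)$ is $1$-Lipschitz on $\Lambda'$. Hence there is a switch $v$ that is not kept, such that $a=a_v$ and $b=b_v$ are kept and
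$$
\|F(x_a)-F(x_b)\|\leq3TM_p.
$$
It remains to bound $\ell=d_Y(x_a,x_b)$ from below. As $\Theta$ has no triangle, $\gamma_a$ and $\gamma_b$ do not touch, so $\ell\geq2$. For each vertex of a geodesic from $x_a$ to $x_b$ in $Y$, choose a kept walk through it, starting with $\gamma_a$ and ending with $\gamma_b$. Consecutive choices are equal or adjacent in $\Theta$. This gives a path of length at most $\ell$ from $a$ to $b$ in $\Theta$ that avoids $v$, and so a cycle through $v$ of length at most $\ell+2$. Therefore $\ell\geq g-1\geq S/T-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, each of (3) and (5) implies (1)]
Assume that $X$ does not have property A. Let $r$ and $\epsilon$ be as in Proposition \ref{prop:elek}, with $r=1$ if $X$ is a connected graph. Let $\Delta$ bound the degrees of $X_r$, and let $T=T(\Delta,\epsilon)$. Choose pairwise disjoint induced subgraphs $G_1,G_2,\dots$ of $X_r$ such that $G_k$ is an $(\epsilon,(k+4)T)$-expander. Let $(p_k)$ be a sequence in which every positive integer occurs infinitely often, and let $Y_k\subseteq G_k$ be given by Theorem \ref{thm:finite} for the exponent $p_k$.

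Suppose that the family $(Y_k)$ embeds uniformly coarsely into some $L^q$, with control functions $\rho_\pm$. The embeddings are then $\rho_+(1)$-Lipschitz. Fix an integer $p\geq q$. For each of the infinitely many $k$ with $p_k=p$, we get
$$
\rho_-(k)\leq3TM_p\,\rho_+(1).
$$
This is impossible, as $\rho_-$ tends to infinity. In particular, if $X$ is a connected graph, then (5) fails.

For (3), we assemble the $Y_k$ into one space. Fix $x_0\in X$ and a strictly increasing sequence of positive integers $D_k$ such that the graph $Y_k$ has diameter at most $D_k$ and lies in $B_X(x_0;D_k)$. Give $Y=\bigsqcup_kY_k$ the metric that restricts to the path metric on each $Y_k$, and puts points of $Y_k$ and $Y_l$ at distance $D_k+D_l$ for $k\neq l$. Then $Y$ is a space. Its inclusion into $X$ is injective and $r$-Lipschitz, and so regular. By the previous paragraph, $Y$ does not embed coarsely into $L^q$ for any $q\in[1,\infty)$. Thus (3) fails.
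\end{proof}

\section{Consequences}\label{sec:consequences}

Theorems \ref{thm:SW} and \ref{main} together describe the range of validity of the limit operator method in terms of embeddings alone.

\begin{corollary}\label{cor:fredholm}
Let $X$ be a space. Invertibility of all limit operators characterises the Fredholm band-dominated operators on $\ell^2(X)$ if and only if every space with a regular map to $X$ embeds coarsely into Hilbert space. \qed
\end{corollary}

Next, coarse embeddability is not itself hereditary.

\begin{corollary}\label{cor:subgraph}
There is a connected graph $X$ of bounded degree that embeds coarsely into Hilbert space, and has a connected induced subgraph $Y$ that does not embed coarsely into $L^p$ for any $p\in[1,\infty)$.
\end{corollary}

\begin{proof}
By \cite[Theorem 1.4]{AGS}, there are finite connected $4$-regular graphs $G_k$ with girth tending to infinity that embed uniformly coarsely into Hilbert space, say by maps $F_k$. By Remark \ref{rem:girth} we may assume, after passing to a subsequence, that $G_k$ is a $(1,(k+4)T(4,1))$-expander. Choose $Y_k\subseteq G_k$ as in the proof of Theorem \ref{main}, and a vertex $y_k\in Y_k$. Form $X$ from a ray and the graphs $G_k$ by joining the $k$-th vertex of the ray to $y_k$, and let $Y$ be induced on the ray and the sets $Y_k$. Each $Y_k$ is isometrically embedded in $Y$, so $Y$ embeds coarsely into no $L^p$. On the other hand, send the $k$-th vertex of the ray to $k\in\R$, and $x\in G_k$ to $k\oplus(F_k(x)-F_k(y_k))$, using mutually orthogonal Hilbert spaces for different $k$. This is a coarse embedding of $X$.
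\end{proof}

\begin{remark}
The embedding of $X$ restricts to a Lipschitz map from $Y$ to Hilbert space under which the balls of any given radius have preimages of bounded cardinality. In particular, $Y$ contains no weakly embedded expander. The first graphs of bounded degree that embed coarsely into no $L^p$ and contain no weakly embedded expander were found in \cite{AT}. Note also that all limit spaces of $X$ and of $Y$, in the sense of \cite[Section 3]{SW}, are trees.
\end{remark}

A finitely generated group is exact if and only if its Cayley graphs have property A \cite{GK,Ozawa}. In this case a single random subgraph is enough to test condition (5) of Theorem \ref{main}.

\begin{corollary}\label{cor:percolation}
Let $X$ be the Cayley graph of a group $\Gamma$ with respect to a finite generating set. Consider Bernoulli bond percolation on $X$ with any parameter in $(0,1)$ for which infinite clusters exist almost surely, and give each cluster its own path metric. If $\Gamma$ is exact, then every cluster embeds coarsely into Hilbert space. If $\Gamma$ is not exact, then almost surely no infinite cluster embeds coarsely into $L^p$ for any $p\in[1,\infty)$.
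\end{corollary}

\begin{proof}
By Theorem \ref{main}, it suffices to show that for each of the countably many finite connected subgraphs $Y$ of $X$, almost surely every infinite cluster contains an isometric copy of $Y$.

Let $B$ be a ball containing $Y$. With positive probability an infinite open path starts in $B$. Considering its last visit to $B$, we find adjacent vertices $z\notin B$ and $z'\in B$ such that, with positive probability, an infinite open path starts at $z$ and avoids $B$. This event depends only on the edges with no end in $B$. Choose a path in $B$ from $z'$ to $Y$ that meets $Y$ only in its last vertex. Independently, and with positive probability, the open edges with an end in $B$ are exactly $zz'$, the edges of this path, and the edges of $Y$. When both events occur, $Y$ lies in an infinite cluster and is attached to the rest of that cluster at a single vertex, so it is isometrically embedded.

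By ergodicity, almost surely some infinite cluster contains an isometric copy of $Y$. Lyons and Schramm \cite[Theorem 1.1]{LS} proved that for Bernoulli percolation on a Cayley graph, a translation invariant measurable property of clusters almost surely holds either for all infinite clusters or for none. This finishes the proof.
\end{proof}

The corollary applies in particular to the non-exact groups of \cite{Osajda} that themselves embed coarsely into Hilbert space.

Our last application is to finite metric spaces. Linial, Magen and Naor \cite{LMN} showed that regular graphs of degree at least $3$ and girth $g$ have Euclidean distortion at least a constant multiple of $\sqrt g$, whereas Ostrovskii \cite{Ost} showed that their $L^1$-distortion can stay bounded as $g$ tends to infinity. On passing to a subgraph one always gets a linear lower bound, for every $p$.

\begin{corollary}\label{cor:distortion}
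For all $p\in[1,\infty)$ and $\Delta\geq3$ there is $c>0$ such that every finite graph of girth $g$ with degrees between $3$ and $\Delta$ has a connected induced subgraph, all of whose embeddings into $L^p$ have bi-Lipschitz distortion at least $cg$.
\end{corollary}

\begin{proof}
By Remark \ref{rem:girth}, the graph is a $(1,S)$-expander for $S=\lfloor g/2\rfloor-1$. Let $T=T(\Delta,1)$. If $S\geq4T$, then the subgraph given by Theorem \ref{thm:finite} has distortion at least $(S/T-2)/(3TM_{\lceil p\rceil})$. The remaining values of $g$ are bounded, and are covered by taking $c$ small.
\end{proof}

\begin{remark}
The spaces $Y$ that we construct are not Cayley graphs, even if $X$ is one. Our arguments therefore do not decide whether coarse embeddability pulls back along regular maps between finitely generated groups.
\end{remark}

\appendix

\section{Local hyperfiniteness}\label{app}

The material here is due in substance to Elek \cite{Elek}; see also \cite{BNSWW} and \cite[Section 2]{FLZ}. We include it because we need both the metric and the graph form of Proposition \ref{prop:elek}.

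We rely on the metric sparsification property, discussed in \cite[Section 7]{SW}. By \cite[Proposition 4.1]{CTWY} and \cite{Sako}, a space $X$ has property A provided that for every $m\in\N$ there is $D$ with the following property: for every finite positive measure $\mu$ on $X$, there are sets of diameter at most $D$, at mutual distance at least $m$, whose union has measure at least $\mu(X)/2$.

\begin{definition}
An \emph{$(\epsilon,K)$-partition} of a graph with $n$ vertices is a partition of the vertices into sets of cardinality at most $K$, such that at most $\epsilon n$ edges join different sets. A graph is \emph{locally hyperfinite} if for every $\epsilon>0$ there is $K$ such that all of its finite induced subgraphs have $(\epsilon,K)$-partitions.
\end{definition}

\begin{lemma}\label{lem:weighted}
Let $G$ be a countable, locally hyperfinite graph with degrees at most $\Delta$, and let $\delta>0$. Then there is $K$ such that for every finite positive measure $\mu$ on the vertices, there is a set $Z$ of vertices with $\mu(Z)\leq\delta\mu(G)$ whose removal leaves components with at most $K$ vertices.
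\end{lemma}

\begin{proof}
Choose an integer $L\geq2$ with $(\Delta+3)/L\leq\delta$, and let $K$ correspond to $\epsilon=L^{-L-1}$. We may assume that $\mu(G)=1$. We remove vertices in four rounds.

First, remove a set of measure at most $1/L$ so that finitely many vertices remain, all of positive mass. Second, remove each $x$ that has a neighbour $y$ with $\mu(y)>L\mu(x)$; these vertices have total mass at most $\Delta/L$. The function $h(x)=\lfloor\log_L\mu(x)\rfloor$ now changes by at most one along each remaining edge. Third, remove the vertices for which $h$ lies in a fixed residue class modulo $L$, chosen so that their mass is at most $1/L$. On each component $G'$ of what remains, the masses of vertices differ by a factor of at most $L^L$. Fourth, take an $(\epsilon,K)$-partition of each $G'$, and remove one end of every edge that joins different parts. This removes mass at most $\epsilon L^L\mu(G')=\mu(G')/L$ from $G'$. In total we have removed mass at most $(\Delta+3)/L$.
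\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:elek}]
Suppose that every $X_m$ is locally hyperfinite, and apply Lemma \ref{lem:weighted} to $X_m$ with $\delta=1/2$. The resulting components have diameter at most $mK$ and mutual distance more than $m$, so $X$ has property A. As we assume that it does not, some $X_r$ is not locally hyperfinite.

Suppose next that $X$ is a connected graph that is locally hyperfinite. Given $m$ and $\mu$, define a measure by $\mu'(x)=\mu(B(x;m))$. Apply Lemma \ref{lem:weighted} to $\mu'$, with $\delta=1/(2\sup_x|B(x;m)|)$. The $m$-neighbourhood of the resulting set $Z$ has $\mu$-measure at most $\mu'(Z)\leq\mu(X)/2$. Two points outside this neighbourhood that are at distance at most $m$ lie in the same component of $X\setminus Z$. So again $X$ has property A. Thus for graphs we may take $r=1$.

Now let $\Delta$ bound the degrees of $X_r$. Choose $\epsilon\in(0,1]$ such that for no $K$ do all finite induced subgraphs of $X_r$ have $(2\epsilon,K)$-partitions. Let $S\in\N$ and a finite set $Z\subseteq X$ be given, and put $K=(\Delta+1)^S$. Some finite induced subgraph $G$ disjoint from $Z$ has no $(\epsilon,K)$-partition. Otherwise, treating the points of $Z$ as singletons would give a $(2\epsilon,K)$-partition of every finite induced subgraph with at least $\Delta|Z|/\epsilon$ vertices; as the smaller subgraphs can be left in one piece, this would contradict the choice of $\epsilon$.

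Starting from $G$, repeatedly delete a set $U$ of at most $K$ vertices that satisfies $|\partial U|<\epsilon|U|$ in the current graph. If this exhausted $G$, the deleted sets would form an $(\epsilon,K)$-partition. So the process stops at a non-empty induced subgraph in which every set of at most $K$ vertices satisfies $|\partial U|\geq\epsilon|U|$. Balls of radius $S$ have at most $K$ vertices, so this subgraph is an $(\epsilon,S)$-expander.
\end{proof}

\end{document}
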